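\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}{Question}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\rest}{{\restriction}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbU}{\mathbb{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Req}{\mathrm{Req}}
\newcommand{\Ban}{\mathrm{Ban}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\GCH}{\mathrm{GCH}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\ot}{ot}

\title{A Small Ultrafilter on $\omega_1$}
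\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\begin{abstract}
We show that it is consistent, relative to $\ZFC$ alone, that $2^{\aleph_0}=2^{\aleph_1}=\aleph_3$ and some uniform ultrafilter on $\omega_1$ is generated by $\aleph_2$ sets. This answers a question of Kunen.

In the same model, the ideal of countable subsets of $\omega_1$ is $\aleph_2$-dense, the strong polarized partition relation holds for $\omega_3$ and $\omega_1$, and not every uniform ultrafilter on $\omega_1$ is Tukey-top.
\end{abstract}

\section{Introduction}
No uniform ultrafilter on $\omega_1$ is countably complete, and a long line of work asks how simple such an ultrafilter can nevertheless be. Many of the known examples come from dense ideals. Laver \cite{Laver82} used an $\aleph_1$-dense ideal to build an ultrafilter on $\omega_1$ that is generated by $\aleph_1$ sets modulo the ideal. Foreman \cite{Foreman} obtained ultrafilters with small ultrapowers on $\omega_2$, and Eskew and Hayut \cite{EH} obtained them on all the $\omega_n$ at once.

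These constructions do not reduce the most basic measure of complexity, the total number of generators. A uniform ultrafilter on a regular cardinal $\kappa$ needs at least $\kappa^+$ generators, and the ideals of \cite{EH} imply $\GCH$. Kunen showed that a nonprincipal ultrafilter on $\omega$ can consistently have fewer than $2^{\aleph_0}$ generators. He asked whether a uniform ultrafilter on $\omega_1$ can have fewer than $2^{\aleph_1}$; see \cite{BMS,RS}.

The analogous question has a positive answer at supercompact cardinals, by unpublished work of Carlson and by \cite{GS14,BFFM}, and at certain singular cardinals \cite{GS12}. Raghavan and Shelah \cite{RS} answered it at a weakly inaccessible continuum and at $\aleph_{\omega+1}$. All of these results use large cardinals, through completeness or indecomposability properties that no uniform ultrafilter on $\omega_1$ has. We settle the original question.

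\begin{theorem*}[Main Theorem]
If $\ZFC$ is consistent, then it is consistent that $2^{\aleph_0}=2^{\aleph_1}=\aleph_3$ and there is a uniform ultrafilter on $\omega_1$ generated by $\aleph_2$ sets.
\end{theorem*}

The values $\aleph_2<\aleph_3$ are the least possible. Our ultrafilter also comes from a dense ideal, but this time the ideal itself costs nothing to generate.

\begin{corollary*}[Main Corollary]
In the same model:
\begin{enumerate}
\item The ideal of countable subsets of $\omega_1$ is $\aleph_2$-dense.
\item Every function from $\omega_3\times\omega_1$ to $\omega$ is constant on some $X\times Y$ with $|X|=\aleph_3$ and $|Y|=\aleph_1$.
\item Some uniform ultrafilter on $\omega_1$ is not Tukey-equivalent to $[2^{\aleph_1}]^{<\omega}$.
\end{enumerate}
\end{corollary*}

Benhamou, Moore and Serafin \cite{BMS} proved the consistency of (3) from large cardinals, using Laver's ultrafilter. Thus no large cardinals are needed for it.

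We first build a model of $2^{\aleph_1}=\aleph_2$ with a family of systems of equations in $\aleph_3$ Boolean variables. Each system has size at most $\aleph_1$, and any $\aleph_1$ of them are almost contained in another. We then add a generic point that almost solves every system. This adds $\aleph_3$ reals, yet it adds no splitting real, and every new uncountable subset of $\omega_1$ contains an old one.

Several ingredients are adapted from earlier work. The second forcing is related to those of Grigorieff \cite{Grigorieff} and Shelah \cite{Shelah}, and its fusion property is obtained generically, in the spirit of Jensen \cite{Jensen}. The preparation descends from Koszmider's forcings for chains modulo finite \cite{Kos98,Kos00}. It uses Todor\v{c}evi\'c's method of models as side conditions, and as in Asper\'o and Mota \cite{AM}, a model acts on an initial segment of an iteration. It runs along a variant of Velleman's simplified morasses \cite{Velleman}. Section~\ref{sec:hom} plays the role that Laver's theorem \cite{Laver84} plays for products of Sacks forcing, and it uses minimal flows as in \cite{Furstenberg}.

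Section~\ref{sec:prelim} sets up the combinatorics of the ground model. Section~\ref{sec:hom} introduces a forcing that prevents one given real from being splitting. In Section~\ref{sec:iteration} we define the preparatory iteration, and in Section~\ref{sec:proper} we prove that it preserves $\omega_1$. In Section~\ref{sec:reals} we add the generic point. Section~\ref{sec:applications} derives the results above, using only the statement of Theorem~\ref{thm:extension}. Section~\ref{sec:questions} lists some questions. For background on forcing, see \cite{Jech}.

\section{Preliminaries}\label{sec:prelim}
The symbols $\subseteq^*$ and $=^*$, and the word ``almost'', always mean modulo a finite set. We let $\chi$ be a large regular cardinal. Elementary submodels of $H_\chi$ are assumed to contain the fixed objects of the construction.

If $u,v$ are functions from sets of ordinals to $\{0,1,*\}$, then $d(u,v)$ is the set of their \emph{conflicts}, the places where one is $0$ and the other is $1$.

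\subsection{Frames}
\begin{definition}
A \emph{frame} of height $\zeta\le\omega_2$ is a sequence $\la c_\xi,T_\xi:\xi<\zeta\ra$, with a well-ordering of each $T_\xi$, satisfying (1)--(5).
\begin{enumerate}
\item $c_\xi:\xi\to2$, and each $d(c_\eta,c_\xi)$ is finite.
\item $T_\xi\subseteq{}^\xi\{0,1,*\}$ and $T_0=\{\emptyset\}$.
\item For some initial segment $I$ of $T_\xi$, the set $T_{\xi+1}$ consists of $v^\frown*$ for $v\in I$, and of $v^\frown0$ and $v^\frown1$ for $v\in T_\xi\setminus I$. The nodes outside $I$ are said to \emph{split}.
\item For limit $\xi$, $v\in T_\xi$ iff $d(v,c_\xi)$ is finite and $v\rest\eta\in T_\eta$ for all $\eta<\xi$.
\end{enumerate}
A \emph{word} from $\eta$ to $\xi$ is a function $\sigma:[\eta,\xi)\to2$ with $d(\sigma,c_\xi)$ finite. Each $v\in T_\eta$ has a unique extension $v\sigma\in T_\xi$ that has no conflict with $\sigma$.
\begin{enumerate}
\item[5.] Each map $v\mapsto v\sigma$ is increasing.
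\end{enumerate}
\end{definition}

When the levels are clear, we write $vc$ for $v(c\rest[\eta,\xi))$. Distinct nodes of $T_\xi$ have a conflict. So a node is determined by the finite set $d(v,c_\xi)$, and $|T_\xi|\le\aleph_1$. By (3) and (5), if $u\le v$ in $T_\eta$, then
\begin{equation}\label{eq:order}
\text{on $[\eta,\xi)$, the node $u\sigma$ agrees with $v\sigma$ wherever $u\sigma$ is not $*$.}
\end{equation}

A \emph{chart} of level $\xi$ is an increasing map $f:T_\xi\to\omega_3$. Put $f\sqsubseteq f'$ if there is a word $\sigma$ such that $f(v)=f'(v\sigma)$ for all $v$. Fix $\tau:\omega_2\to\omega_2\times\omega_2$ taking each value unboundedly often.

\begin{lemma}\label{lem:frame}
Assume $\GCH$. In a forcing extension with the same cardinals and the same $\omega_1$-sequences of ordinals, there are a frame of height $\omega_2$ and a $\sqsubseteq$-directed set $\cE$ of charts such that:
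\begin{enumerate}
\item $\Theta=\bigcup_{f\in\cE}\ran f$ has size $\aleph_3$.
\item If $f\in\cE$ has level $\eta$ and $i<\omega_2$, then for unboundedly many $\xi$ with $\tau(\xi)=(\eta,i)$ there is $f'\in\cE$ of level $\xi$ with $f(v)=f'(vc_\xi)$.
\item Every element of $H_\chi$ belongs to some $M\prec H_\chi$ of size $\aleph_1$, closed under $\omega$-sequences, with the following property. There is $f\in\cE$ of level $\delta=M\cap\omega_2$ such that the charts $f_\eta:T_\eta\to\omega_3$ given by $f_\eta(v)=f(vc_\delta)$, for $\eta<\delta$, form a cofinal subset of $\cE\cap M$.
\end{enumerate}
\end{lemma}
\begin{proof}
A condition is a frame of height $\zeta+1<\omega_2$ together with a chart $f$ of level $\zeta$. Put $s'\le s$ if the frame is end-extended and $f\sqsubseteq f'$. Put $s'\le^*s$ if moreover $c_\zeta\subseteq c_{\zeta'}$ and $f(v)=f'(vc_{\zeta'})$.

Suppose that $\sigma$ witnesses $s'\le s$, and let $\zeta'<\xi<\omega_2$. Add levels up to $\xi$ at which no node splits, and let the new $c$'s be $c_\zeta\cup\sigma$ followed by zeros. This gives $s''\le s'$ with $s''\le^*s$, and (2) follows by density.

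A $\le^*$-descending sequence of limit length less than $\omega_2$ has a canonical $\le^*$-lower bound. Its top word is the union of the $c_{\zeta_i}$, its top level is given by clause (4), and its chart is the direct limit of the charts. Hence no $\omega_1$-sequences of ordinals are added.

Among $\aleph_3$ conditions, there are two with the same frame whose charts $f,f'$ agree on an initial segment $I$, while the rest of $\ran f$ lies below the rest of $\ran f'$. Splitting the nodes outside $I$ gives a common extension. So the forcing is $\aleph_3$-c.c. Splitting all nodes shows that $\Theta$ is unbounded.

For (3), take a ground model $M_0\prec H_\chi$ of size $\aleph_1$, closed under $\omega$-sequences and containing a given condition and name. Below that condition, choose a $\le^*$-descending $\omega_1$-sequence of members of $M_0$ meeting every dense open set in $M_0$. Its canonical lower bound forces that the generic extension of $M_0$ is as required.
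\end{proof}

From now on, $V$ is such an extension of $L$. We call the models in (3) \emph{suitable}.

\subsection{Side conditions}
Fix a $\square_{\omega_1}$-sequence $\la C_\lambda:\lambda<\omega_2\text{ limit}\ra$ and surjections $g_\xi:\omega_1\to\xi$ for $0<\xi<\omega_2$. Let $\mathfrak H$ be $H_{\omega_2}$ with predicates for these and for the frame. Put
\[\cA=\{N\cap\xi: N\prec\mathfrak H\text{ is countable, and }\xi\in N\text{ is a limit ordinal }\ge\omega_1\}.\]
For $A\in\cA$, let $o(A)=A\cap\omega_1$, and let $\bar A$ consist of $A$ and its limit points, including $\sup A$.

If $A=N\cap\xi$, let $c_A=c_\xi\rest(\sup A\setminus A)$. For $\eta\in A$ we have $d(c_\eta,c_\xi)\subseteq N$, so $c_A$ agrees with $c_\eta$ on $\eta\setminus A$. In particular, $c_A$ depends only on $A$. A node is \emph{outside} $A$ if it has a conflict with $c_A$. An \emph{$A$-word} is a word that has no conflict with $c_A$.

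Call $N$ \emph{good} if $N=N'\cap M$, where $M$ is suitable, $N'\prec H_\chi$ is countable, and $M\in N'$. Then $N\prec H_\chi$ and $A_N:=N\cap\omega_2\in\cA$. Every element of $H_\chi$ belongs to a good model. A node whose level is in $N$ belongs to $N$ iff it is not outside $A_N$. When $N$ is fixed, we call $B\in\cA$ \emph{small} if $o(B)<o(A_N)$.

\begin{lemma}\label{lem:models}
Let $A,B\in\cA$.
\begin{enumerate}
\item If $\lambda\in\bar A$ has cofinality $\omega$, then $C_\lambda\subseteq A$ and $\ot(C_\lambda)\le o(A)$.
\item If $\xi\in\bar A\cap\bar B$ and $o(A)\le o(B)$, then $A\cap\xi\subseteq B$ and $c_B\rest\xi\subseteq c_A$.
\item If $N$ is good and $B$ is small, then $\nu=\max(\bar B\cap\bar A_N)\in N$, and $B^-:=B\cap\nu\in\cA\cap N$. In particular, $\bar B\cap\bar A_N\subseteq N$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $A=N'\cap\xi$. If $\lambda\in N'$, then $C_\lambda$ is a countable element of $N'$. Otherwise $\lambda'=\min(N'\cap\omega_2\setminus\lambda)$ has cofinality $\omega_1$, and $C_\lambda=C_{\lambda'}\cap N'$ has order type $o(A)$.

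(2) If $\xi\in A\cap B$ is nonzero, then $A\cap\xi=g_\xi[o(A)]\subseteq g_\xi[o(B)]$, and $c_A\rest\xi$, $c_B\rest\xi$ are restrictions of $c_\xi$. If $\xi\notin A\cap B$, then $\cf(\xi)=\omega$, and we apply the first case to the members of $C_\xi$.

(3) Both sets are closed under successors, so $\cf(\nu)=\omega$. If $\nu\notin N$, the proof of (1) gives $\ot(C_\nu)=o(A_N)>o(B)$, which is impossible. Thus $B^-=\bigcup_{0<\xi\in C_\nu}g_\xi[o(B)]\in N$.
\end{proof}

\subsection{Equations}
We regard nodes as variables over $\mathbb Z_2$. An \emph{equation} of level $\xi$ is either a \emph{constant} $v=\epsilon$ or a \emph{link} $v=u+\epsilon$, where $u<v$ are in $T_\xi$ and $\epsilon<2$. Its \emph{head} is $v$, and the \emph{tail} of a link is $u$.

A \emph{system} is a set of equations of one level with distinct heads. A variable is \emph{free} in it if it is not a head. Following tails from any variable, one reaches a constant or a free variable in finitely many steps. So every assignment to the free variables extends uniquely, and continuously, to a solution.

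Words act on equations, and we call $e\sigma$ a \emph{copy} of $e$. By \eqref{eq:order}, two copies of $e$ with the same head are equal. Let $\rho(e)=\max d(u,v)+1$ for a link, and $\rho(e)=0$ for a constant. Then $\rho(e\sigma)=\rho(e)$. If $e$ has level $\xi$ and $\rho(e)\le\eta\le\xi$, then $e$ is a copy of a unique equation $e\rest\eta$ of level $\eta$. For $\eta\ge\xi$, put $e\rest\eta=e$.

\begin{definition}
Let $c$ be a word from $0$ to $\zeta$. The \emph{basic sets} with word $c$ are the following sets of equations $e$ of levels at most $\zeta$, with head $v$ and tail $u$.
\begin{itemize}
\item $Z^0(c)$ consists of the equations with $d(v,c)=\emptyset$.
\item $Z^1(\eta,c)$ consists of the links with $d(v,c)\subseteq\eta<\rho(e)$.
\item For $A\in\cA$ such that $c$ is an $A$-word, $Z^2(A,c)$ consists of the links such that $d(u,c)\cup d(v,c)\not\subseteq A$ and $d(v,c)\setminus A\subseteq\eta<\rho(e)$ for some $\eta\in A$.
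\end{itemize}
Sets of the last two kinds are \emph{link sets}. At levels up to $\sup A$, the set $Z^2(A,c)$ does not depend on $c$, and we denote it by $Z_A$.
\end{definition}

The members of $Z^0(c)$ of a given level all have the same head. By \eqref{eq:order}, every basic set $Z$ satisfies
\begin{equation}\label{eq:down}
e\sigma\in Z\implies e\in Z.
\end{equation}

\begin{lemma}[Traces]\label{lem:trace}
Let $N$ be good, let $\delta\in A_N$, and let $\lambda$ be least with $N\cap\delta\subseteq\lambda$.
\begin{enumerate}
\item Let $e\notin N$ have level $\delta$. If the head of $e$ is in $N$, or if $e$ lies in a basic set belonging to $N$, then $e\in Z_{A_N}$.
\item Let $Z$ be basic, with word $c$ of length at least $\lambda$. There is a finite union $Z^*$ of basic sets in $N$ that contains every $e\in N$ of level at most $\delta$ with $e\rest\lambda\in Z$. If $Z$ is a link set, so are the pieces of $Z^*$. A piece of the third kind occurs only if $Z=Z^2(B,c)$ with $B$ small, and then it has the form $Z^2(B^-,c^*)$.
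\item Let $v\in T_\delta\setminus N$. There is $Y\in N$ with $v\in Y\subseteq T_\delta$ such that for all $u\in Y\cap N$, we have $u<v$ and no link set in $N$ contains a link $v=u+\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the definitions, since every word in $N$ is an $A_N$-word and every countable element of $N$ is a subset of $N$.

(2) Let $c^*:\delta\to2$ agree with $c$ on $N\cap\delta$ and with $c_\delta$ elsewhere. Then $c^*\in N$, and $d(v,c^*)=d(v\rest\lambda,c)\cap N$ for nodes $v\in N$ of level at most $\delta$. For $\eta<\delta$, write $\eta^*=\min(A_N\setminus\eta)$. For the first two kinds of basic sets, take $Z^0(c^*)$ and $Z^1(\eta^*,c^*)$. Here we use that $\rho(e)-1\in N$ for links $e\in N$.

Now let $Z=Z^2(B,c)$ and $\nu=\max(\bar B\cap\bar A_N)$, so that $B\cap N\subseteq\nu$. Suppose $e\in N$ and $e\rest\lambda\in Z$.

If $\rho(e)>\nu$, let $\eta=\max(\bar B\cap\rho(e))\ge\nu$. Then $d(v,c^*)\subseteq\eta$, so $e\in Z^1(\eta^*,c^*)$. Only finitely many $\eta$ arise, since an increasing $\omega$-sequence of them would converge to a point of $\bar B\cap\bar A_N$ above $\nu$.

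If $\rho(e)\le\nu$, then $u$ or $v$ has a conflict with $c_B$ below $\rho(e)$. By Lemma~\ref{lem:models}(2), $B$ is small. The same lemma then shows that $c^*$ agrees with $c$ below $\min(\nu,\lambda)$ and is a $B^-$-word. Hence $e\in Z^2(B^-,c^*)$.

(3) Let $\mu\in A_N$ be least with $d(v,c_\delta)\setminus N\subseteq\mu$. Then $v\in T_\mu\sigma$ for some word $\sigma\in N$ from $\mu$ to $\delta$. Let $Y$ be the part of $T_\mu\sigma$ below the least member of $N\cap T_\delta$ above $v$, or all of $T_\mu\sigma$ if there is no such member. A link $e$ between members of $Y$ has $\rho(e)\le\mu$. If such a link with head $v$ were in a link set from $N$, then $d(v,c_\delta)\setminus N\subseteq\eta<\rho(e)$ for some $\eta\in N$. This contradicts the choice of $\mu$.
\end{proof}

\section{The homogenizing forcing}\label{sec:hom}
Let $J$ be a countable set of nodes of one level, and let $\psi_n:2^J\to2$ be continuous for $n<\omega$. We will add a system on whose solutions infinitely many $\psi_n$ are constant. It is essential that we can still keep prescribed variables free while doing so.

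For $P\subseteq J$, let $\Gamma(P)$ be the group of those $g\in2^J$ whose support is a finite subset of $P$, and let $\Gamma=\Gamma(J)$. A subset of a group is \emph{syndetic} if finitely many of its translates cover the group.

We use the dense-set form of the Halpern--L\"auchli theorem \cite{HL}; see also \cite[Chapter 3]{Todorcevic}. Applied to the trees of finite binary sequences along enumerations of the pieces of a partition, it reads as follows.

\begin{theorem}[Halpern--L\"auchli]\label{thm:HL}
Let $\Pi$ be a finite partition of a countable set $J$, and color $\Gamma(J)$ with finitely many colors. There are a color and a finite partial function $h$ from $J$ to $2$ such that for every finite $F\supseteq\dom h$ there are finite sets $\Delta_P\subseteq\Gamma(P)$, for $P\in\Pi$, with the following properties. The restrictions to $F\cap P$ of the members of $\Delta_P$ are exactly the extensions of $h\rest P$, and every member of $\sum_P\Delta_P$ has the given color.
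\end{theorem}

\begin{lemma}\label{lem:flow}
There are $\epsilon<2$ and $S\subseteq\Gamma$ with $0\in S$ such that for all finite $\Delta\subseteq S$ and $F\subseteq J$:
\begin{enumerate}
\item $\{g\in\Gamma(J\setminus F):\Delta+g\subseteq S\}$ is syndetic in $\Gamma(J\setminus F)$.
\item For infinitely many $n$ there is $g\in\Gamma(J\setminus F)$ such that $\psi_n=\epsilon$ on $\Delta+g$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $\Gamma$ acts by translation on the compact space of ultrafilters on $\omega\times\Gamma$ whose projection to $\omega$ is nonprincipal. Let $X$ be a minimal nonempty closed invariant subset. The map $\mathcal U\mapsto\lim_{(n,g)\to\mathcal U}g$ from $X$ to $2^J$ is continuous and equivariant, hence onto. Choose $\mathcal U\in X$ that maps to $0$, and put
\[\epsilon=\lim_{(n,g)\to\mathcal U}\psi_n(g),\qquad S=\{h\in\Gamma:\lim_{(n,g)\to\mathcal U}\psi_n(g+h)=\epsilon\}.\]
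The set $Y=\{(n,g):g\in\Gamma(J\setminus F)\text{ and }\psi_n=\epsilon\text{ on }\Delta+g\}$ belongs to $\mathcal U$, which gives (2). The set in (1) is $\{g:Y\in\mathcal U+g\}$. It is syndetic because finitely many translates of any nonempty open subset of $X$ cover $X$.
\end{proof}

For a system $s$ on a finite $F\subseteq J$, regard its set of solutions $K_F(s)$ as a subset of $\Gamma(F)$. Let
\[S(F,s)=\{g\in\Gamma(J\setminus F):K_F(s)+g\subseteq S\}.\]

\begin{definition}
The poset $\bbC(J,\vec\psi)$ consists of the triples $(F,s,Z)$ such that $s$ is a system on a finite $F\subseteq J$, $S(F,s)\neq\emptyset$, and $Z$ is a finite union of link sets, restricted to the level of $J$. An extension enlarges all three coordinates. Its new equations must avoid $Z$ and have heads outside $F$.

For a finite partition $\Pi$ of $J$, a condition is \emph{$\Pi$-rich} if for every finite $F'\subseteq J\setminus F$ there are finite $\Delta_P\subseteq\Gamma(P\setminus F)$ such that $\Delta_P$ realizes every pattern on $F'\cap P$ and $\sum_{P\in\Pi}\Delta_P\subseteq S(F,s)$.
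\end{definition}

The poset is $\sigma$-centered. The third coordinate can always be enlarged, and this does not affect richness.

\begin{lemma}\label{lem:hom}
Let $\Pi$ be a finite partition of $J$.
\begin{enumerate}
\item The $\Pi$-rich conditions are dense.
\item Let $(F,s,Z)$ be $\Pi$-rich, let $F'\subseteq J\setminus F$ be finite, and let $L\subseteq F'$ have at most one point in each piece. Suppose that whenever $v\in L$ and $w\notin F\cup F'$ lie in the same piece, we have $v<w$ and both links $w=v+i$ avoid $Z$. Then some extension forces that the members of $L$ are free and that $w=0$ is in the generic system for each $w\in F'\setminus L$.
\item The generic system meets every ground model link set finitely, and infinitely many $\psi_n$ are constantly $\epsilon$ on its solutions.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Lemma~\ref{lem:flow}(1), finitely many translates of $S(F,s)$ cover $\Gamma(J\setminus F)$. One of them contains the sums in Theorem~\ref{thm:HL} for some $h$. After translating $h$, the same is true of $S(F,s)$ itself. Add $h$ to $s$ as a set of constants.

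(2) Take sets $\Delta_P$ for $F'$, and choose $g_P^0\in\Delta_P$ vanishing on $F'$. If $L\cap P=\{v\}$, choose $g^1_P\in\Delta_P$ whose support meets $F'$ exactly in $v$. Otherwise let $g^1_P=g^0_P$. Let $F''$ consist of $F\cup F'$ and the supports of these elements.

For $w\in(F''\cap P)\setminus(F\cup L)$, add $w=g^0_P(w)$ if $g^0_P(w)=g^1_P(w)$, and add $w=v+g^0_P(w)$ otherwise. The resulting system $s''$ has $K_{F''}(s'')\subseteq S$, so $(F'',s'',Z)$ is as required.

(3) The first assertion is clear. For the second, let $(F,s,Z)$ be $\{J\}$-rich. By Lemma~\ref{lem:flow}(2), there are an arbitrarily large $n$ and some $g\in\Gamma(J\setminus F)$ with $\psi_n=\epsilon$ on $K_F(s)+g$. Add constants giving the values of $g$ to the finitely many variables outside $F$ on which $\psi_n$ depends. By richness, the result is a condition.
\end{proof}

\section{The iteration}\label{sec:iteration}
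We define posets $\bbQ_\xi\subseteq\bbQ'_\xi\subseteq\bbQ_{\xi+1}$ by recursion. The step to $\bbQ'_\xi$ adds a system $t_\xi$ of level $\xi$, which almost contains each copy of each earlier system. The next step adds $s_\xi$ by a homogenizing forcing $\bbC_\xi$, and we put $t^+_\xi=t_\xi\cup s_\xi$. A finite support iteration would exhaust the variables at stages of cofinality $\omega$. The commitments defined below prevent this.

\subsection{The posets $\bbC_\xi$}
For each $\eta$, list in a sequence of length $\omega_2$ all pairs $(a,\dot\phi)$ such that $a\subseteq T_\eta$ is countable and $\dot\phi$ is a nice $\bbQ_\eta$-name for a sequence of continuous maps $\phi_n:2^a\to2$. If $\tau(\xi)=(\eta,i)$ with $\eta<\xi$, the \emph{task} at $\xi$ is the $i$th pair, transported to level $\xi$ by $c_\xi$. At other levels, take a trivial task with $a=\emptyset$.

Fix enumerations of the sets $T_\xi$ in order type at most $\omega_1$. Let $b_\xi$ be the least initial segment of the enumeration of $T_\xi$ that contains $ac_\xi$ and is closed under taking tails in $t_\xi$. Let $J_\xi$ be the set of variables in $b_\xi$ that are free in $t_\xi$. On solutions of $t_\xi$, each $\phi_n$ is a continuous function $\psi_n$ of the variables in $J_\xi$. Put $\bbC_\xi=\bbC(J_\xi,\vec\psi)$.

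\subsection{Conditions}
A \emph{part} of a basic set is obtained by removing countably many equations and, optionally, keeping only those whose heads lie in a given countable set.

\begin{definition}
There are five kinds of \emph{demands}. Each acts at certain levels, where it requires or bans equations.
\begin{enumerate}
\item A \emph{label} requires one equation.
\item A \emph{promise} is a pair $(\sigma,X)$, where $\sigma$ is a word from $\eta$ to $\xi>\eta$ and $X\subseteq T_\eta$ is countable or cofinite. It acts at $\xi$, and requires $e\sigma$ for each $e\in t^+_\eta$ with head in $X$. We call $\eta$ its \emph{source}.
\item A \emph{guard} for $A\in\cA$ acts on an initial segment of $\bar A$. At such a level $\xi$ it bans $Z_A$. It requires $e\sigma$ whenever $\eta\in A\cap\xi$, $\sigma$ is an $A$-word from $\eta$ to $\xi$, and $e\in t_\eta$ has its head outside $A$.
\item A \emph{ban} acts at one level, and bans a part of a basic set.
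\item A \emph{commitment} for $A\in\cA$ acts on the intersection of $A$ with an interval. It bans those members of a fixed part of a basic set whose heads are outside $A$.
\end{enumerate}
\end{definition}

We identify demands whose parameters agree on the levels at or below those where they act. A set $p$ of demands determines, for each $\xi$, a name $\Req^p_\xi$ for the set of equations required at $\xi$ and a set $\Ban^p_\xi\in V$ of equations banned at $\xi$.

A basic set is \emph{legal} for $p$ at $\xi$ if it is of one of the first two kinds, or if it is $Z^2(A,c)$ and the guard for $A$ on $\bar A\cap\xi$ is an initial part of a guard in $p$. It is legal for a filter if it is legal for some member.

\begin{definition}
A condition $p\in\bbQ_\gamma$ consists of finitely many demands acting below $\gamma$ and, for finitely many $\xi<\gamma$, a triple $p(\xi)$. Its restriction $p\rest\xi$ is obtained by cutting everything off below $\xi$. We require that:
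\begin{enumerate}
\item Wherever a commitment for $A$ acts, so does a guard for $A$. Wherever a ban or commitment acts, its basic set is legal for $p$.
\item For every $\xi<\gamma$, $p\rest\xi$ forces that $\Req^p_\xi$ is a system disjoint from $\Ban^p_\xi$.
\item If $p(\xi)$ is defined, the restriction of $p$ to $\bbQ'_\xi$ forces $p(\xi)\in\bbC_\xi$.
\end{enumerate}
Here $\bbQ'_\xi$ is defined like $\bbQ_{\xi+1}$, but with no triple at $\xi$. Put $q\le p$ if each demand of $p$ is an initial part of a demand of $q$, and $q(\xi)\le p(\xi)$ whenever the latter is defined. Finally, $t_\xi$ is the union of the sets $\Req^p_\xi$ for $p$ in the generic filter.
\end{definition}

We say that $p$ \emph{marks} $v\in T_\xi$ if it bans at $\xi$ a part of some $Z^0(c)$ with $d(v,c)=\emptyset$. Only finitely many nodes of each level are marked. Each member of $\Ban^p_\xi$ either has a marked head or lies in one of finitely many legal link sets.

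If $q\le p\rest\xi$ in $\bbQ_\xi$, then $q\cup p$, taken with the stronger triples, is a condition. The same holds for $\bbQ'_\xi$. So these posets are complete suborders of $\bbQ=\bbQ_{\omega_2}$, and $\bbQ_{\xi+1}$ is equivalent to $\bbQ'_\xi*\dot\bbC_\xi$. By CH, $|\bbQ_\xi|\le\aleph_1$ for $\xi<\omega_2$. Direct limits are taken at uncountable cofinalities. Hence $\bbQ\cap M=\bbQ_{M\cap\omega_2}$ for suitable $M$, and $\bbQ$ is $\aleph_2$-c.c.

\begin{lemma}[Commitments]\label{lem:commit}
Let $\cf(\xi)=\omega$, let $p\in\bbQ_\xi$, and let $B_1,\dots,B_k$ be the sets whose guards in $p$ act cofinally below $\xi$. Let $Z$ be legal for $p$ at $\xi$, with word $c$ of length at least $\xi$. The following holds for all large enough $\eta\in C_\xi$.

If $q\le p\rest(\eta+1)$ forces $t_\eta\cap Z=s$ with $s$ finite, then we may add to $q\cup p$, for each $l$, a commitment for $B_l$ on $(\eta,\xi)$ that bans $Z$ except for the copies $ec$, $e\in s$. The resulting condition forces that every member of $Z$ which these guards would require at a level in $(\eta,\xi]$ is such a copy.
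\end{lemma}
\begin{proof}
Note that $C_\xi\subseteq\bigcap_l B_l$. Take $\eta$ so large that only these guards and their commitments act in $(\eta,\xi)$. If $Z=Z^2(A,c)$ and $\xi$ is a limit point of $A$, then $\eta\in A$ and $s=\emptyset$. In every other case, we can take $\eta$ so large that heads of members of $Z$ have no conflict with $c$ in $[\eta,\xi)$. Either way, a copy of $e\in s$ that lies in $Z$ is $ec$.

An equation required at a level in $(\eta,\xi]$ is a copy of some $e\in t_{\eta'}$ with head outside $B_l$, where $\eta'\in B_l$. Since $\eta\in B_l$, we may take $\eta'\ge\eta$. If the copy lies in $Z$, so does $e$, by \eqref{eq:down}. By induction on levels, the commitments are in force at $\eta'$, so $e$ is a member of $s$ or a copy of one. Thus no required equation is banned.
\end{proof}

\begin{lemma}[Coherence]\label{lem:coherence}
Let $G_\xi\subseteq\bbQ_\xi$ be generic, and let $p\in\bbQ'_\xi/G_\xi$.
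\begin{enumerate}
\item $\Req^p_\xi\cap Z$ is finite for every basic $Z$ that is legal for $G_\xi$ at $\xi$.
\item For every word $\sigma$ from $\eta<\xi$ to $\xi$, some promise $(\sigma,X)$ with $X$ cofinite can be added to $p$ in the quotient.
\end{enumerate}
Consequently, it is forced that $t^+_\xi\cap Z$ is finite and that $t^+_\eta\sigma\subseteq^*t_\xi$.
\end{lemma}
\begin{proof}
The last sentence follows from (1), (2) and Lemma~\ref{lem:hom}(3) by density. We argue by induction on $\xi$, the case $\xi=0$ being trivial.

Suppose a guard for $B$ acts at $\xi$, and $\xi$ is not a limit point of $B$. Let $\eta=\max(\bar B\cap\xi)$. Everything this guard requires at $\xi$ is a copy of a member of $t_\eta$ by one of at most two words. So, apart from what is required by guards cofinal in $\xi$, both $\Req^p_\xi$ and the set $t_\eta^+\sigma$ of (2) are almost contained in
\begin{equation}\label{eq:bound}
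\begin{cases}
t^+_{\xi-1}0\cup t^+_{\xi-1}1&\text{if $\xi$ is a successor,}\\
t_\zeta c_\xi\text{ for all large $\zeta<\xi$}&\text{if $\xi$ is a limit.}
\end{cases}
\end{equation}
These are systems, and they meet $Z$ finitely by induction and \eqref{eq:down}. For the cofinal guards, (1) follows from Lemma~\ref{lem:commit} by density.

For (2), suppose the guard for $B$ is cofinal, and take $\zeta\in C_\xi$ such that $c_\xi\rest[\zeta,\xi)$ is a $B$-word. A member of $t_\zeta c_\xi$ with head outside $B$ is itself required by this guard, and the guard requires nothing with any other kind of head. So all but finitely many members of $t^+_\eta\sigma$ can be added to the system $\Req^p_\xi$. By induction, only finitely many of them are banned.
\end{proof}

\section{Preservation of $\omega_1$}\label{sec:proper}
Fix a good $N$ containing the iteration. Call a condition \emph{guarded} if it has a guard for $A_N$ acting at all levels of $\bar A_N$ available in the poset under discussion.

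\begin{lemma}\label{lem:outside}
Let $q\in N\cap\bbQ$ and $\xi\in A_N$. Every guarded condition of $\bbQ_\xi$ forces that the guard for $A_N$ requires $\Req^q_\xi\setminus N$ and bans $\Ban^q_\xi\setminus N$. Moreover, $q$ has a guarded extension.
\end{lemma}
\begin{proof}
The assertion about bans is Lemma~\ref{lem:trace}(1). That lemma also shows, for $\eta\in N\cap\xi$, that every equation of $t_\eta$ with head in $N$ belongs to $N$. Hence $b_\eta\subseteq N$ and $s_\eta\subseteq N$. So a member of $\Req^q_\xi\setminus N$ has the form $e\sigma$, where $\sigma\in N$ and $e\in t_\eta$ has its head outside $A_N$.

Now add the guard to $q$ and check the levels by induction. The guard requires a system: if two of its equations have the same head, then the one from the lower level is already required at the level where the other starts. This system avoids $Z_{A_N}$ by \eqref{eq:down}, and none of its heads is in $N$. At levels in $N$, no equation in $N$ belongs to $Z_{A_N}$. Together with the first paragraph, this gives clause (2) in the definition of a condition.
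\end{proof}

Thus, to combine a guarded $p$ with some $q\in N$ at a level $\xi\in N$, it suffices to check that
\begin{equation}\label{eq:test}
(\Req^p_\xi\cup\Req^q_\xi)\cap N\text{ is a system disjoint from }\Ban^p_\xi\cup\Ban^q_\xi.
\end{equation}
Suppose $B$ is not small and $\xi\in\bar B\cap N$. By Lemma~\ref{lem:models}(2), no node of $N\cap T_\xi$ is outside $B$. So guards and commitments for $B$ neither require nor ban any equation in $N$.

\begin{theorem}\label{thm:proper}
Guarded conditions are $N$-generic in $\bbQ_\xi$ for $\xi\in A_N\cup\{\omega_2\}$. Hence $\bbQ$ preserves $\omega_1$.
\end{theorem}

We argue by induction on $\xi$. As $\bbC_\delta$ is c.c.c., at successor steps it suffices to treat $\bbQ'_\delta$. In each case we fix a dense open $D\in N$ and a guarded $p\in D$, and we find $q\in D\cap N$ compatible with $p$.

\subsection{Limit steps}
Let $\xi$ be a limit, and let $\lambda=\sup(N\cap\xi)$. Choose a large $\eta\in C_\lambda$, so that $p$ has no triples in $(\eta,\lambda)$ and the only demands acting there are guards and commitments cofinal in $\lambda$. By Lemma~\ref{lem:models}(3), one of these can belong to a small $B$ only if $\lambda=\xi$, and then the guard for $B$ is in $N$.

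For each such commitment for a small $B$, let $Z$ be its basic set, and take $Z^*$ from Lemma~\ref{lem:trace}(2). Apply Lemma~\ref{lem:commit} to all the pieces of these sets $Z^*$, with the same large $\eta$. Call the resulting condition $p$ again. The finite sets $s$ lie in $N$ by Lemma~\ref{lem:trace}(1), so the new commitments for small sets belong to $N$.

Above $\eta$, the new commitments ban every $e\in N$ that an old commitment for a small $B$ bans. Otherwise $e=e_0c^*$ for some $e_0\in s$. For large $\eta$, $c^*$ is a $B$-word above $\eta$, so the head of $e_0$ is outside $B$. The guard for $B$ would then require $e$, although $p$ bans it.

Let $G\subseteq\bbQ_{\eta+1}$ be generic with $p\rest(\eta+1)\in G$. By induction, $N[G]\cap V=N$. By elementarity, there is $q\in D\cap N$ with $q\rest(\eta+1)\in G$ that contains the small cofinal guards and their new commitments. Let $r\in G$ extend both restrictions.

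We check level by level that $r\cup p\cup q$ is a condition. The condition $q$ acts only at levels in $N\cap\lambda$. At any such level $\zeta>\eta$, we have $\Req^p_\zeta\cap N\subseteq\Req^q_\zeta$ and $\Ban^p_\zeta\cap N\subseteq\Ban^q_\zeta$. This gives \eqref{eq:test}.

\subsection{Levels of cofinality at most $\omega$}
Let $p\in\bbQ'_\delta$, where $\delta\in N$ and $\cf(\delta)\le\omega$. Let $G\subseteq\bbQ_\delta$ be generic with $p\rest\delta\in G$.

Let $R_0\in N[G]$ be the union of a system as in \eqref{eq:bound}, with $\zeta\in N$ large, and the sets required at $\delta$ by the small guards of $p$. For $\delta=0$, let $R_0=\emptyset$. Then $\Req^p_\delta\cap N\subseteq^*R_0$. By Lemma~\ref{lem:coherence}(2), we may also assume $R_0\subseteq^*\Req^p_\delta$. By Lemma~\ref{lem:outside}, the exceptions are in $N$. So there is $R\in N[G]$ with
\[\Req^p_\delta\cap N\subseteq R\subseteq\Req^p_\delta.\]

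By Lemma~\ref{lem:trace}(2), $\Ban^p_\delta\cap N$ is contained in a finite union $Z^*$ of basic sets in $N$. By Lemma~\ref{lem:trace}(1), $\Req^p_\delta\cap Z^*\subseteq R$. Elementarity gives $q\in D\cap N$ with $q\rest\delta\in G$ and $\Req^q_\delta\cap Z^*\subseteq R\subseteq\Req^q_\delta$. Then \eqref{eq:test} holds, so $p$ and $q$ are compatible.

\subsection{Levels of cofinality $\omega_1$}
Let $p\in\bbQ'_\delta$, where $\delta\in N$ and $\cf(\delta)=\omega_1$. Let $\lambda=\sup(N\cap\delta)$, and call $[\lambda,\delta]$ the \emph{gap}. The systems added in the gap are not in the extension of $N$, and $p$ carries them into level $\delta$. We must steer them to agree with a reflection of $p$.

By \eqref{eq:bound} and Lemma~\ref{lem:coherence}, we may assume that $p\rest\delta$ forces $\Req^p_\delta=^*t^+_\zeta c_\delta$ for some $\zeta\in[\lambda,\delta)$. Let $\vec v=(v^1,\dots,v^k)$ list the nodes of $T_\delta\setminus N$ marked by $p$.

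Fix a generic $G_\lambda\subseteq\bbQ_\lambda$ containing $p\rest\lambda$, and work in $V[G_\lambda]$. All extensions are taken in the quotient by $G_\lambda$. Their restrictions to $\lambda$ are tacitly strengthened within $G_\lambda$ to force the facts we use.

A node of $N\cap T_\delta$ has no conflict with $c_\delta$ above $\lambda$. We identify it with its restrictions to the levels of the gap, and call all of these \emph{$N$-nodes}. An \emph{$N$-equation} is an equation in the gap whose head is an $N$-node. If $e$ is in the gap and $e\sigma$ is an $N$-equation, then so is $e$, and $e\sigma$ is its copy along $c_\delta$. We identify these too. The phrases ``on $E$'' and ``off $E$'' refer to equations whose heads are, respectively are not, in $E$.

\medskip\noindent\emph{Step 1: choosing possible reflections.}
A \emph{pattern} is a quadruple $(E,\pi,\eta,Z^*)\in N$, where $E\subseteq T_\delta$ is finite, $\pi$ is a finite system, $\eta<\delta$, and $Z^*$ is a set of links. Relative to a generic filter for $\bbQ_\delta$, a pair $(q,\vec w)\in D\times T_\delta^k$ \emph{fits} the pattern if:
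\begin{itemize}
\item $q\rest\delta$ is in the filter, and $\Req^q_\delta=^*t^+_{\zeta'}c_\delta$ for some $\zeta'<\delta$;
\item on $E$, the system $\Req^q_\delta$ equals $\pi$;
\item off $E$, it contains $t^+_\eta c_\delta$ and avoids $Z^*$;
\item every node of $T_\delta$ marked by $q$ is in $E$ or is an entry of $\vec w$.
\end{itemize}
Filters containing $p\rest\delta$ are $N$-generic by induction. For such filters and for pairs in $N$, fitting depends only on $G_\lambda$.

Call $Y\in N$ a \emph{neighborhood} if $\vec v\in Y\subseteq T_\delta^k$. Choose neighborhoods $Y_0\supseteq Y_1\supseteq\cdots$ such that every neighborhood contains one of them. We may assume that $Y_0$ consists of injective tuples whose $l$th entry lies in the set given by Lemma~\ref{lem:trace}(3) for $v^l$. List the patterns so that each appears infinitely often. Choose pairwise disjoint tuples $\vec w_j\in Y_j\cap N$ in turn. Whenever possible, choose $\vec w_j$ so that some $(q,\vec w_j)\in N$ fits the $j$th pattern.

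Let $P_l=\{w^l_j:j<\omega\}$. By Lemma~\ref{lem:trace}(2),(3), for each $w\in P_l$ and each link set $Z$, the following holds at every level of the gap:
\begin{equation}\label{eq:tight}
\text{for almost all $w'\in P_l$, $w<w'$ and both links $w'=w+i$ avoid $Z$.}
\end{equation}
For $\lambda\le\xi<\delta$, let $\Pi_\xi$ be the partition of $J_\xi$ into the sets $P_l\cap J_\xi$ and the remainder.

\medskip\noindent\emph{Step 2: preparing $p$.}
Extend $p\rest\delta$ so that whenever $\xi\ge\lambda$ is the source of a promise of $p$, the restriction of $p$ to $\bbQ'_\xi$ decides $b_\xi$ and forces that $p(\xi)$ is $\Pi_\xi$-rich. To do this, treat the largest untreated source $\xi$ by extending $p\rest(\xi+1)$, using Lemma~\ref{lem:hom}(1). Any new sources lie below $\xi$, so the process terminates.

For large $\eta\in N\cap\delta$, the system $R=t^+_\eta c_\delta$ contains almost all the $N$-equations that promises and guards of $p$ carry directly from below $\lambda$ into the gap. For promises, and for guards not cofinal in $\lambda$, this follows from Lemma~\ref{lem:coherence} as in \eqref{eq:bound}. Guards cofinal in $\lambda$ are not small, so by Lemma~\ref{lem:models}(2) they carry no $N$-equation from below $\lambda$. Fix such an $\eta$.

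Apply Lemma~\ref{lem:trace}(2) to each link set used by a guard, ban or commitment of $p$ in the gap, and let $Z^*\in N$ be the union of the results. Its pieces are legal, so $R\cap Z^*$ is finite. Let $E$ be a finite set of $N$-nodes containing:
\begin{itemize}
\item the heads of $R\cap Z^*$ and of the exceptional equations in the previous paragraph;
\item every $N$-node that, at some level of the gap, is marked by $p$, is the head of a label of $p$, or lies in the first coordinate of a triple of $p$.
\end{itemize}

We next record the equations on $E$ that we cannot or will not avoid. By recursion on $\xi$ in the gap, let $\pi_\xi$ be the set of equations on $E$ that $p$ would require at $\xi$ if, for $\lambda\le\xi'<\xi$, the systems $t_{\xi'}$ and $t^+_{\xi'}$ were $\pi_{\xi'}$ and $\pi^+_{\xi'}$. The set $\pi^+_\xi$ is needed only when $\xi$ is a source. If $p(\xi)=(F,s,Z)$, it consists of $\pi_\xi$, the equations of $s$ on $E$, and the constants $v=0$ for those $v\in E\cap b_\xi\setminus F$ that are not heads of $\pi_\xi$. This recursion uses only finitely much information about the systems below $\lambda$, so its result is in $V$.

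\medskip\noindent\emph{Step 3: steering through the gap.}

\begin{claim}\label{claim:steer}
Suppose that:
\begin{itemize}
\item $\bar t$ is a system that differs from some $t^+_{\bar\eta}c_\delta$, $\bar\eta\in N\cap\delta$, by a finite subset of $N$, and off $E$ it contains $R$ and avoids $Z^*$;
\item $\bar Z\in N$ is a finite union of link sets that are legal for $G_\lambda$ at $\delta$;
\item $L$ is a set of entries of a single $\vec w_j$, none of which is in $E$ or is a head of $\bar t$.
\end{itemize}
Call an $N$-equation of level $\xi$ \emph{unwanted} if its head is in $E$ and it is not in $\pi_\xi$, or if its head is in $L$, or if it is off $E$ and in $\bar Z\setminus\bar t$. Then $p$ has an extension $p'$ that marks no new nodes of $T_\delta$ outside $E\cup L$ and forces the following. The system $\Req^{p'}_\delta$ is the union of $\Req^p_\delta$ and the $N$-equations of $\bar t$ off $E$. It contains $\pi_\delta$ and contains no unwanted equation.
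\end{claim}
\begin{proof}
For each guard of $p$, say for $B$, consider the levels $\min(B\setminus\mu)$, where $\mu=\lambda$ or $\mu\in d(c_B,c_\delta)\setminus\lambda$. Call those that lie in the gap the \emph{$B$-stations}. A \emph{station} is a $B$-station, a source in the gap, or $\delta$. There are finitely many stations. Add the following demands to $p$.
\begin{itemize}
\item At each station, require the $N$-equations of $\bar t$ off $E$. This takes one promise with source $\bar\eta$ and countable $X$, together with finitely many labels.
\item At each station, ban the unwanted equations.
\item For each guard of $p$, add commitments against the unwanted equations at its levels in the gap.
\end{itemize}
These are legitimate demands in $V$, since $\bar t\cap\bar Z$ is finite. We will also extend the triples at the sources, which may involve strengthening the part of the condition already constructed.

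Call an $N$-equation off $E$ \emph{acceptable} if it is not unwanted and $\bar t$ has no other equation with the same head. We show by induction on $\xi$ that we obtain a condition, and that it forces:
\begin{itemize}
\item[(I)] $\pi_\xi\subseteq t_\xi$. Every $N$-equation that a guard of $p$ carries up from level $\xi$ is in $\pi_\xi$ or is acceptable. If $\xi$ is a source, then $t^+_\xi$ equals $\pi^+_\xi$ on $E$, and its $N$-equations off $E$ are acceptable.
\end{itemize}

Assume this below $\xi$. The condition built so far extends $p\rest\xi$, so $\Req^p_\xi$ is a system avoiding $\Ban^p_\xi$. By (I), it equals $\pi_\xi$ on $E$. Its $N$-equations off $E$ come either from below $\lambda$, in which case they are in $R$ and hence in $\bar t$, or from the gap. So they are acceptable. Thus $\Req^p_\xi$ avoids the new bans and is consistent with the newly required equations. The latter lie in $N$, avoid $Z^*$, and have heads outside $E$. So they avoid $\Ban^p_\xi$, and they are not unwanted. Hence the demands at level $\xi$ are consistent.

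Suppose a guard for $B$ carries an $N$-equation $e\in t_\xi$ upward. Then $\xi\in B$, and the head $v$ of $e$ is outside $B$. By the commitments, $e$ is not unwanted. Suppose also that $v\notin E$ is the head of some $\bar e\in\bar t$, and let $\xi_0\le\xi$ be the last $B$-station. Then $c_\delta\rest[\xi_0,\xi)$ is a $B$-word, so $v\rest\xi_0$ is outside $B$. Since $\bar e\in t_{\xi_0}$, the guard ensures $\bar e\in t_\xi$. Hence $e=\bar e$.

Finally, let $\xi$ be a source, with $p(\xi)=(F,s,Z)$. As $\xi$ is a station, $t_\xi$ equals $\pi_\xi$ on $E$, its $N$-equations off $E$ are acceptable, and it contains those of $\bar t$. Replace $Z$ by $Z\cup\bar Z$. By \eqref{eq:tight}, Lemma~\ref{lem:hom}(2) applies to $L\cap J_\xi$ and a large enough finite $F'\supseteq(E\cup L)\cap J_\xi\setminus F$. Extend the triple accordingly. Then $t^+_\xi$ equals $\pi^+_\xi$ on $E$. An $N$-equation of $s_\xi$ off $E$ avoids $\bar Z$, and its head is not in $L$. That head is free in $t_\xi$, so it is not a head of $\bar t$. This proves (I).

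At $\xi=\delta$ we obtain the claim.
\end{proof}

\noindent\emph{Step 4: reflection.}
Apply Claim~\ref{claim:steer} with $\bar t=R$, $\bar Z=Z^*$ and $L=\emptyset$, obtaining $p'\in D$. Take a generic $G_\delta\supseteq G_\lambda$ containing $p'\rest\delta$. By Lemmas~\ref{lem:trace}(1) and~\ref{lem:outside}, we have $\pi_\delta\in N$, and the guard for $A_N$ requires $R\setminus N$ and bans $Z^*\setminus N$ at $\delta$. So $(p',\vec v)$ fits the pattern $(E,\pi_\delta,\eta,Z^*)$.

By the elementarity of $N[G_\delta]$, every neighborhood contains the second coordinate of a fitting pair from $N$. This is a fact about $V[G_\lambda]$. By Step 1, there are therefore $q\in N$ and $j$ such that $(q,\vec w_j)$ fits the pattern and $\vec w_j$ is disjoint from $E$.

Now discard $p'$ and $G_\delta$, and apply the claim to $p$ again. This time, let $\bar t=\Req^q_\delta$, let $\bar Z$ be the union of the link sets used by $q$ at $\delta$, and let $L$ consist of the entries of $\vec w_j$ that are free in $\bar t$. Call the result $p''$.

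The system $\Req^{p''}_\delta$ contains $\Req^q_\delta\cap N$. Any other member of it that lies in $N$ avoids $\bar Z$, and its head is not marked by $q$. Thus \eqref{eq:test} holds for $p''$ and $q$. Since $q\rest\delta\in G_\lambda$, these conditions are compatible. This completes the proof of Theorem~\ref{thm:proper}.\qed

\section{Adding $\aleph_3$ reals}\label{sec:reals}
Let $G\subseteq\bbQ$ be generic, and let $W=V[G]$. Then $W$ has the same cardinals as $V$, and $W\models2^{\aleph_1}=\aleph_2$.

\begin{theorem}\label{thm:extension}
In $W$ there is an $\aleph_2$-c.c.\ poset $\bbP$ that preserves $\omega_1$ and forces:
\begin{enumerate}
\item For every $F:\omega_1\to W$, there is a sequence $\la F_\alpha:\alpha<\omega_1\ra\in W$ of finite sets with $F(\alpha)\in F_\alpha$ for all $\alpha$.
\item Every uncountable subset of $\omega_1$ has an uncountable subset in $W$.
\item Every function from $\omega$ to $2$ is constant on an infinite set in $W$.
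\item $2^{\aleph_0}=2^{\aleph_1}=\aleph_3$.
\end{enumerate}
\end{theorem}

A chart $f\in\cE$ of level $\xi$ transports $t^+_\xi$ to a system $t^f$ in the variables $\Theta$. By Lemma~\ref{lem:coherence}, $f\sqsubseteq f'$ implies $t^f\subseteq^*t^{f'}$. Let $\cJ$ be the set of systems on $\Theta$ that are almost contained in some $t^f$. Write $K(t)\subseteq2^\Theta$ for the compact set of solutions of $t$. Write $t-E$ for the result of deleting from $t$ the equations with heads in $E$. Put
\[\bbP=\{K(t):t\in\cJ\},\]
ordered by inclusion.

\begin{lemma}\label{lem:meet}
Let $r,t\in\cJ$, let $O$ be open, and let $z\in K(r)\cap K(t)\cap O$. Let $Z$ be a set of links with $t\cap Z$ finite. There is $r'\in\cJ$ such that $r\subseteq r'=^*r\cup t$, $(r'\setminus r)\cap Z=\emptyset$, and $z\in K(r')\subseteq K(t)\cap O$.
\end{lemma}
\begin{proof}
Add to $r$ those equations of $t\setminus Z$ whose heads are free in $r$. As $\cE$ is directed, only finitely many equations of $t$ are now missing. Their variables, and those of a basic neighborhood of $z$ inside $O$, depend on finitely many free variables. Add constants giving these free variables their values in $z$.
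\end{proof}

So two conditions are compatible iff they intersect. A generic filter therefore consists of the conditions satisfied by a single point $x\in2^\Theta$. By density, $x$ satisfies almost all the equations of each $t\in\cJ$.

Call a family $\mathcal R$ of clopen sets \emph{large} if for every $t\in\cJ$ and finite $E\subseteq\Theta$, one can add to $t$ finitely many constants with heads outside $E$, obtaining a system whose solution set lies inside a member of $\mathcal R$.

\begin{lemma}[Fusion]\label{lem:fusion}
Let $M$ be suitable, with $\delta$ and $f$ as in Lemma~\ref{lem:frame}, and let $t_M\in\cJ$ be the image of $t_\delta$ under $f$. Then $t_M$ almost contains every member of $\cJ\cap M[G]$. For every finite $E\subseteq M\cap\Theta$:
\begin{enumerate}
\item If $D\in M[G]$ is dense in $\bbP$, then finitely many members of $D\cap M[G]$ cover $K(t_M-E)$.
\item If $\mathcal R\in M[G]$ is large, then $K(t_M-E)$ lies inside a member of $\mathcal R$.
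\item For each $\gamma\in M\cap\omega_3$, infinitely many members of $M\cap\Theta\setminus\gamma$ are free in $t_M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify $T_\delta$ with $M\cap\Theta$ through $f$. The first assertion follows from Lemmas~\ref{lem:frame}(3) and~\ref{lem:coherence}. Since $\bbQ\cap M=\bbQ_\delta$, the sets $\cJ\cap M[G]$, $D\cap M[G]$ and $\mathcal R\cap M[G]$ are coded in $V[G\cap\bbQ_\delta]$. We use density arguments in the quotient of $\bbQ'_\delta$ over this model.

Let $p$ be a condition of the quotient. We may assume that $R=\Req^p_\delta$ is almost equal to some $t^{f_\eta}$, so that $R\in M[G]$. Enlarge $E$ to contain the marked nodes, and let $Z$ be the union of the link sets used by $p$ at $\delta$. By Lemma~\ref{lem:coherence}, $Z$ meets each member of $\cJ\cap M[G]$ finitely. Call $r\in\cJ\cap M[G]$ \emph{allowed} if it contains $R-E$, has no heads in $E$, and $r\setminus R$ avoids $Z$. If $r$ is allowed, then by adding a promise and finitely many labels to $p$ we can force $r\subseteq t_M$.

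(1) Start with $r=R-E$, and treat each $h:E\to2$ in turn, regarded as a set of constants. Choose $K(t_h)\in D\cap M[G]$ below $K(r\cup h)$. By Lemma~\ref{lem:meet}, we can enlarge $r$ to an allowed system with $K(r\cup h)\subseteq K(t_h)$. At the end, the sets $K(t_h)$ cover $K(r)$.

(2) Apply largeness inside $M[G]$ to $R-E$ and $E$. The result is allowed.

(3) By elementarity, infinitely many members of $M\cap\Theta\setminus\gamma$ are free in $R$. We can add a ban on all equations with any one of them as head.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
Every condition meets $K(t_M-E)$ for some finite $E$. By Lemma~\ref{lem:fusion}(1), it follows that every maximal antichain in $M[G]$ is contained in $M[G]$. So $\bbP$ is $\aleph_2$-c.c.

(1) Given a condition and a name for $F$, take $M$ with both in $M[G]$. The condition has an extension $K$ inside some $K(t_M-E)$. For each $\alpha$, finitely many conditions deciding $F(\alpha)$ cover $K$. This proves (1), and shows that $\omega_1$ is preserved. Conditions deciding different values are disjoint compact sets. So we also see that for every $F:\omega_1\to2$ in $W[x]$, there is a sequence in $W$ of continuous maps $\phi_\alpha:2^\Theta\to2$ with $F(\alpha)=\phi_\alpha(x)$.

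(2) Let $X\in W[x]$ be an uncountable subset of $\omega_1$. Take a sequence in $W$ of clopen sets $O_\alpha$ such that $\alpha\in X$ iff $x\in O_\alpha$. Let $k$ be least such that for some $t_0\in\cJ$ satisfied by $x$, the following holds for uncountably many $\alpha$: there is $F_\alpha\subseteq\Theta$ of size at most $k$ such that every solution of $t_0$ agreeing with $x$ on $F_\alpha$ lies in $O_\alpha$. Fix such $t_0$ and $F_\alpha$. For $\beta<\omega_1$, let
\[\mathcal R_\beta=\{O\text{ clopen}:K(t_0)\cap O\subseteq O_\alpha\text{ for some }\alpha>\beta\}.\]

We show that $\mathcal R_\beta$ is large in $W$. Given $t$ and $E$, enlarge $E$ so that $x$ satisfies $t-E$. Call a variable \emph{tied} if it, or one of its successive tails in $t$, belongs to $E$. Some condition satisfied by $x$ lies inside $K(t_0)\cap K(t-E)$ and decides $x\rest E$. All tied variables are constant on this condition. By the minimality of $k$, only countably many $F_\alpha$ contain a tied variable. Take one of the others, with $\alpha>\beta$. Give the free variables on which $F_\alpha$ depends in $t$ their values in $x$. Every solution of the resulting system agrees with $x$ on $F_\alpha$, as required.

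By Lemma~\ref{lem:fusion}(2), densely many conditions lie inside a member of each $\mathcal R_\beta$. Take one, $K\subseteq K(t_0)$, in the generic filter. Then $\{\alpha:K\subseteq O_\alpha\}\in W$ is an uncountable subset of $X$.

(3) Let $t\in\cJ$, and let $\la\phi_n:n<\omega\ra\in W$ be continuous maps from $2^\Theta$ to $2$. It suffices to find $t'\supseteq t$ in $\cJ$ such that infinitely many $\phi_n$ have the same constant value on $K(t')$.

Choose $f\in\cE$ of a sufficiently high level $\eta$, so that through $f$ the sequence is given by a listed pair $(a,\dot\phi)$ for $\eta$, say the $i$th. We can also arrange that $t$ is contained in the image of a system consisting of a finite set $l$ and the equations of $t^+_\eta$ with heads in a cofinite set $X$.

Let $p\in\bbQ$ be any condition forcing this. Take $\xi$ and $f'$ as in Lemma~\ref{lem:frame}(2), with $\xi$ above all levels of $p$. Add the promise $(c_\xi\rest[\eta,\xi),X)$ and the labels $lc_\xi$. The result forces $t\subseteq t^{f'}$, and $t^{f'}$ is as required by Lemma~\ref{lem:hom}(3). By density, such a $t'$ exists in $W$.

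(4) Let $\gamma<\omega_3$, and take a suitable $M$ containing $\gamma$. By Lemma~\ref{lem:fusion}(3) and the preservation of $\omega_1$, some countable $b\subseteq\Theta\setminus\gamma$ in $M$ contains infinitely many free variables of $t_M$. So every $t\in\cJ\cap M[G]$ has a free variable in $b$. By elementarity, so does every $t\in\cJ$.

Choose $\aleph_3$ such sets $b_i$, each lying above the previous ones, and enumerate each in type $\omega$. Let $i<j$ and $t\in\cJ$. Changing the value of a free variable in $b_j$ changes no smaller variable. So some solution of $t$ gives different reals on $b_i$ and $b_j$. By Lemma~\ref{lem:meet} and density, the reals $x\rest b_i$ are distinct. Finally, $|\bbP|=\aleph_3=(\aleph_3^{\aleph_1})^W$, so the chain condition gives $2^{\aleph_1}\le\aleph_3$.
\end{proof}

\section{Applications}\label{sec:applications}
\subsection{The ultrafilter}
In $W$, let $\bbU$ consist of the families of at most $\aleph_1$ nonempty subsets of $\omega_1$ that are closed under finite intersections and contain all final segments. Order $\bbU$ by reverse inclusion. It has size $\aleph_2$ and is closed under descending sequences of length at most $\omega_1$. Let $W[x]$ be an extension by $\bbP$.

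\begin{lemma}\label{lem:measure}
Let $X\subseteq\omega_1$ be in $W[x]$. Every $\mathcal B\in\bbU$ has an extension with a member that is contained in $X$ or disjoint from $X$.
\end{lemma}
\begin{proof}
In $W$, write $\mathcal B=\{B_i:i<\omega_1\}$. Choose ordinals $y_{\alpha,n}$, for $\alpha<\omega_1$ and $n<\omega$, such that for each $i<\alpha$ we have $y_{\alpha,n}\in B_i$ for almost all $n$.

By Theorem~\ref{thm:extension}(3), for each $\alpha$ there is an infinite $I_\alpha\in W$ on which the statement $y_{\alpha,n}\in X$ has a constant truth value $\epsilon_\alpha$. By part (1) of that theorem, there is a sequence in $W$ of finite lists such that $(I_\alpha,\epsilon_\alpha)$ occurs in the $\alpha$th list. By part (2), its position in the list and the value $\epsilon_\alpha$ are constant on some uncountable $H\in W$. Hence
\[Y=\{y_{\alpha,n}:\alpha\in H,\ n\in I_\alpha\}\in W.\]
This set is contained in $X$ or disjoint from $X$. It meets every $B_i$, so $\mathcal B\cup\{Y\}$ generates a condition.
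\end{proof}

\begin{proof}[Proof of the Main Theorem]
Force with $\bbU$ over $W[x]$. Easton's lemma says that a $\kappa$-c.c.\ forcing preserves the ${<}\kappa$-distributivity of every ${<}\kappa$-closed forcing of its ground model, for regular uncountable $\kappa$. Taking $\kappa=\omega_2$, we see that $\bbU$ adds no $\omega_1$-sequences of ordinals to $W[x]$. Since $|\bbU|=\aleph_2$, all cardinals are preserved, and $2^{\aleph_0}=2^{\aleph_1}=\aleph_3$ still holds.

By Lemma~\ref{lem:measure}, the union of the generic filter generates a uniform ultrafilter on $\omega_1$. This union is contained in $\mathcal P(\omega_1)^W$, which has size $\aleph_2$.
\end{proof}

\subsection{Density, partitions, and the Tukey order}
\begin{proof}[Proof of the Main Corollary]
By Theorem~\ref{thm:extension}(2), the uncountable members of $\mathcal P(\omega_1)^W$ witness (1).

For (2), let $c:\omega_3\times\omega_1\to\omega$. Each function $c(\gamma,\cdot)$ is constant on one of these $\aleph_2$ sets. So the same set and the same value occur for $\aleph_3$ many $\gamma$.

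For (3), Tukey-equivalent directed sets have the same cofinality. Our ultrafilter has cofinality $\aleph_2$, whereas $[2^{\aleph_1}]^{<\omega}$ has cofinality $\aleph_3$.
\end{proof}

\section{Open Questions}\label{sec:questions}
The set $Y$ in Lemma~\ref{lem:measure} meets $\aleph_1$ prescribed sets, but we have no control over its stationarity.

\begin{question}
Can an ultrafilter on $\omega_1$ with fewer than $2^{\aleph_1}$ generators extend the club filter?
\end{question}

Our side conditions rely on $\square_{\omega_1}$, which is incompatible with Chang's Conjecture.

\begin{question}
Is Chang's Conjecture consistent with a uniform ultrafilter on $\omega_1$ having fewer than $2^{\aleph_1}$ generators?
\end{question}

Finally, we do not know whether the $\aleph_2$-density in the Main Corollary can be improved by passing to a larger ideal.

\begin{question}
Is a normal $\aleph_1$-dense ideal on $\omega_1$ consistent with $2^{\aleph_0}>\aleph_2$?
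\end{question}

\begin{thebibliography}{99}
\bibitem{AM} D. Asper\'o and M. A. Mota, \emph{Forcing consequences of PFA together with the continuum large}, Trans. Amer. Math. Soc. \textbf{367} (2015).
\bibitem{BMS} T. Benhamou, J. T. Moore, and L. Serafin, \emph{Ultrafilters over successor cardinals and the Tukey order}, arXiv:2507.22307.
\bibitem{BFFM} A. Brooke-Taylor, V. Fischer, S.-D. Friedman, and D. Montoya, \emph{Cardinal characteristics at $\kappa$ in a small $\mathfrak u(\kappa)$ model}, Ann. Pure Appl. Logic \textbf{168} (2017).
\bibitem{EH} M. Eskew and Y. Hayut, \emph{Dense ideals}, arXiv:2410.14359.
\bibitem{Foreman} M. Foreman, \emph{An $\aleph_1$-dense ideal on $\aleph_2$}, Israel J. Math. \textbf{108} (1998).
\bibitem{Furstenberg} H. Furstenberg, \emph{Recurrence in ergodic theory and combinatorial number theory}, Princeton University Press, 1981.
\bibitem{GS12} S. Garti and S. Shelah, \emph{The ultrafilter number for singular cardinals}, Acta Math. Hungar. \textbf{137} (2012).
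\bibitem{GS14} S. Garti and S. Shelah, \emph{Partition calculus and cardinal invariants}, J. Math. Soc. Japan \textbf{66} (2014).
\bibitem{Grigorieff} S. Grigorieff, \emph{Combinatorics on ideals and forcing}, Ann. Math. Logic \textbf{3} (1971).
\bibitem{HL} J. D. Halpern and H. L\"auchli, \emph{A partition theorem}, Trans. Amer. Math. Soc. \textbf{124} (1966).
\bibitem{Jech} T. Jech, \emph{Set theory}, third millennium edition, Springer, 2003.
\bibitem{Jensen} R. Jensen, \emph{Definable sets of minimal degree}, Mathematical Logic and Foundations of Set Theory, North-Holland, 1970.
\bibitem{Kos98} P. Koszmider, \emph{On the existence of strong chains in $\mathcal P(\omega_1)/\mathrm{Fin}$}, J. Symbolic Logic \textbf{63} (1998).
\bibitem{Kos00} P. Koszmider, \emph{On strong chains of uncountable functions}, Israel J. Math. \textbf{118} (2000).
\bibitem{Laver82} R. Laver, \emph{Saturated ideals and nonregular ultrafilters}, Patras Logic Symposion, North-Holland, 1982.
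\bibitem{Laver84} R. Laver, \emph{Products of infinitely many perfect trees}, J. London Math. Soc. (2) \textbf{29} (1984).
\bibitem{RS} D. Raghavan and S. Shelah, \emph{A small ultrafilter number at smaller cardinals}, Arch. Math. Logic \textbf{59} (2020).
\bibitem{Shelah} S. Shelah, \emph{$\mathrm{CON}(\mathfrak u>\mathfrak i)$}, Arch. Math. Logic \textbf{31} (1992).
\bibitem{Todorcevic} S. Todor\v{c}evi\'c, \emph{Introduction to Ramsey spaces}, Princeton University Press, 2010.
\bibitem{Velleman} D. Velleman, \emph{Simplified morasses}, J. Symbolic Logic \textbf{49} (1984).
\end{thebibliography}

\end{document}
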